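\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{rema}[prop]{Remark}

\def\ra{\rightarrow}
\def\cM{{\mathcal M}}
\def\cO{{\mathcal O}}
\def\cP{{\mathcal P}}
\def\cX{{\mathcal X}}
\def\bA{{\mathbb A}}
\def\bC{{\mathbb C}}
\def\bP{{\mathbb P}}
\def\bQ{{\mathbb Q}}
\def\bZ{{\mathbb Z}}
\def\CH{\mathrm{CH}}
\def\Br{\mathrm{Br}}
\def\Brnr{\mathrm{Br}_{nr}}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\cores}{cores}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\coker}{coker}

\title[Quartic double fourfolds]{A very general quartic double fourfold is not stably birational to a threefold}
\author{Claude}
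\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A double cover of $\bP^4$ branched along a very general quartic is shown not to be stably birational to any variety of smaller dimension. This holds in every characteristic other than two, and there are smooth examples over $\bQ$.
\end{abstract}

\maketitle

\section{Introduction}

A quartic form $f$ in five variables determines a quartic double fourfold
$$
X_f=\{s^2+f(x,y,z,t,u)=0\}\subset \bP(2,1,1,1,1,1).
$$
Hassett, Pirutka, and Tschinkel \cite{HPT-double} proved that, in characteristic zero, a very general $X_f$ is not stably birational to a point. We show that the point can be replaced by any variety of dimension less than four.

\begin{theo}
\label{theo:main}
Let $f$ be a very general quartic form over an uncountable algebraically closed field of characteristic different from two. Then $X_f$ is not stably birational to any variety of dimension at most three.

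More precisely, let $Y$ be a variety of dimension at most three, $W\subset Y\times\bP^N$ an open subset, and $\phi:W\ra X_f$ a morphism. Then every subvariety $Z\subset W$ which is dominant and generically finite over $X_f$ has even degree over $X_f$.
\end{theo}

The bound on the dimension is optimal. The theorem also shows that $X_f$ is not ruled, and that every dominant rational map from a ruled fourfold to $X_f$ has even degree.

The specialization method of Voisin \cite{Voisin} and Colliot-Th\'el\`ene--Pirutka \cite{CTP}, as refined by Schreieder \cite{Sch-bundles,Sch-slopes}, has recently given the stable irrationality of very general hypersurfaces of degree at least four in all dimensions \cite{Ottem,Hotchkiss,BBPZ}. These results, like that of \cite{HPT-double}, rest on the absence of a decomposition of the diagonal. That property cannot separate a fourfold from all threefolds, since very general quartic double solids share it \cite{Voisin}. Finer questions on stable birational types are studied by Voisin \cite{Voisin-types}, who treats hypersurfaces in $\bP^5$ under the assumption that they have no cohomological decomposition of the diagonal. We make no such assumption. For the failure of ruledness of hypersurfaces, see \cite{Kollar,Fiammengo}.

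We use the reference variety $V=X_{f_0}$ of \cite{HPT-double}, where
$$
f_0=xyt^2+xzu^2+yz\bigl(x^2+y^2+z^2-2(xy+xz+yz)\bigr).
$$
It is birational to the quadric surface bundle of \cite{HPT}, and it carries the unramified Brauer class $\alpha=(x/z,y/z)$. Let $U\subset V$ be the open subset $xyz\neq 0$. The proof depends on two properties:
\begin{itemize}
\item[({\bf O})] Obstruction: $\alpha$ is nonzero at the generic point of $U$, and its evaluation on zero-cycles of $U$ respects rational equivalence.
\item[({\bf T})] Transfers: every correspondence from a smooth projective variety of dimension at most three sends its $2$-primary Brauer classes to zero in the function field of $U$.
\end{itemize}
Property (O) is essentially known from \cite{HPT,Sch-bundles,Sch-slopes}, and we include a short proof. The new ingredient is (T). On a threefold, we lift Brauer classes to $K$-theory with torsion coefficients, so that they can be evaluated on curves as well as on points. On a quadric surface, the class of a point in $K_0$ is the sum of the two lines through it minus a plane section. For $V$, the lines in the fibers are parametrized by a rational variety, and this forces the evaluation to vanish. Testing a class by trying to lift it to $K$-theory is an idea of Atiyah and Hirzebruch \cite{AH}. Benoist and Ottem \cite{BO} used the associated Steenrod operations to detect other stable birational invariants.

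The argument needs no resolution of $V$, and it works in mixed characteristic.

\begin{theo}
\label{theo:Q}
Let $f\in\bZ[x,y,z,t,u]$ be a quartic form congruent to $f_0$ modulo an odd prime. Then the conclusions of Theorem~\ref{theo:main} hold for $X_f$ over $\bC$. For example, they hold for the smooth fourfold
$$
s^2+10f_0+3(x^4+y^4+z^4+t^4+u^4)=0.
$$
\end{theo}

Our proof does not cover characteristic two. Nor does it apply to quartic double covers of higher dimension, such as the fivefolds considered in \cite{Beauville}.

Section~\ref{sect:K} constructs the evaluation map on threefolds. Section~\ref{sect:fiber} establishes (O) and (T), and Section~\ref{sect:proof} contains the specialization argument.

\section{$K$-theory of threefolds}
\label{sect:K}

In this section and the next, $k$ is an algebraically closed field of characteristic different from two. Put $\Lambda=\bQ_2/\bZ_2$. For a finitely generated extension $F/k$, we write $\Br(F)$ for the \emph{$2$-primary part} of the Brauer group. The subgroup $\Brnr(F)$ consists of the classes with zero residue at every divisorial valuation of $F/k$. It is preserved by restriction and corestriction, and it vanishes if $F/k$ is purely transcendental.

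Fix a compatible system of roots of unity in $k$. The theorem of Merkurjev and Suslin \cite{MS} gives an identification
\begin{equation}
\label{eqn:MS}
K_2(F)\otimes\Lambda=H^2(F,\Lambda(2))=\Br(F).
\end{equation}
Under it, transfers correspond to corestrictions, and tame symbols correspond to residues up to sign.

We use Quillen $K$-theory \cite{Quillen} and $K$-theory with coefficients \cite[IV.2]{Weibel}, setting $K_i(-;\Lambda)=\varinjlim K_i(-;\bZ/2^n)$. The latter has pullbacks, projective pushforwards, and localization sequences. It is a module over $K_0$, and flat base change and the projection formula hold. There are natural exact sequences
$$
0\ra K_i(-)\otimes\Lambda\ra K_i(-;\Lambda)\ra K_{i-1}(-)\{2\}\ra 0,
$$
where $\{2\}$ denotes $2$-primary torsion. The group $K_2(k)$ is divisible and $F^*\{2\}=k^*\{2\}$. Hence
\begin{equation}
\label{eqn:split}
K_2(F;\Lambda)=\Br(F)\oplus K_2(k;\Lambda).
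\end{equation}
Restriction preserves both summands. So does the transfer, by the projection formula. Thus the first projection
$$
b:K_2(F;\Lambda)\ra\Br(F)
$$
commutes with restriction and corestriction.

Let $Y$ be a smooth projective variety over $k$. By Roitman's theorem \cite{Roitman,Bloch}, the Albanese map is an isomorphism
\begin{equation}
\label{eqn:roitman}
\CH_0(Y)\{2\}\simeq \mathrm{Alb}(Y)(k)\{2\}\simeq\Lambda^{b_1(Y)}.
\end{equation}
We record two standard consequences. Let $H$ be the middle homology of the last three terms of the Gersten complex,
$$
C_2\ra C_1\ra C_0,\qquad C_i=\bigoplus_{\dim\overline{\{y\}}=i}K_i(k(y)).
$$

\begin{lemm}
\label{lemm:roitman}
If $\dim Y=3$, then $\CH_0(Y)\ra K_0(Y)$ is injective and $H\otimes\Lambda=0$.
\end{lemm}

\begin{proof}
Let $z$ be a zero-cycle whose class in $K_0(Y)$ vanishes. For a closed point $y$ we have $c_3(\cO_y)=2[y]$ \cite[Example 15.3.1]{Fulton}, so $2z=0$ in $\CH_0(Y)$. Let $\cP$ be a Poincar\'e bundle on $Y\times \mathrm{Pic}^0(Y)_{\mathrm{red}}$. The homomorphism
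$$
K_0(Y)\ra \mathrm{Pic}\bigl(\mathrm{Pic}^0(Y)_{\mathrm{red}}\bigr),\qquad
\xi\mapsto\det p_{2*}(p_1^*\xi\cdot[\cP]),
$$
restricts to the Albanese map on zero-cycles of degree zero. Thus $z$ has trivial Albanese image, and $z=0$ by \eqref{eqn:roitman}.

The image of $C_1\ra C_0$ is free, so it splits off from $C_1$. This gives
$$
H_1(C_\bullet\otimes\Lambda)\simeq (H\otimes\Lambda)\oplus\CH_0(Y)\{2\}.
$$
By \eqref{eqn:MS}, Kummer theory, and \cite{BlochOgus}, the left side is $H^2(Y,\mathcal H^3(\Lambda(3)))$. The terms $H^p(Y,\mathcal H^q)$ of the Bloch--Ogus spectral sequence vanish unless $p\le q\le 3$. Hence this group equals $H^5_{\text{\'et}}(Y,\Lambda(3))$, which is cofinitely generated of corank $b_5(Y)=b_1(Y)$. By \eqref{eqn:roitman}, the summand $H\otimes\Lambda$ has corank zero. It is also divisible, so it vanishes.
\end{proof}

\begin{lemm}
\label{lemm:lift}
If $\dim Y\le 3$, then every class
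$$
\gamma\in\Brnr(k(Y))\subset K_2(k(Y);\Lambda)
$$
is the restriction of a class $\kappa\in K_2(Y;\Lambda)$.
\end{lemm}

\begin{proof}
Let $\cM^p$ be the category of coherent sheaves on $Y$ supported in codimension at least $p$. Consider the localization sequence
$$
\bigoplus_D K_2(k(D))\ra K_1(\cM^2)\ra K_1(\cM^1)\xrightarrow{\ \rho\ }
\bigoplus_D k(D)^*\ra K_0(\cM^2),
$$
where $D$ runs over the prime divisors of $Y$. We claim that
\begin{equation}
\label{eqn:claim}
\ker(\rho)\otimes\Lambda=0\qquad\text{and}\qquad \coker(\rho)\text{ is torsion-free}.
\end{equation}
If $\dim Y\le 2$ this is clear, since $K_1(\cM^2)$ is a direct sum of copies of $k^*$ and $K_0(\cM^2)$ is free.

Let $\dim Y=3$. Localization for $\cM^3\subset\cM^2$ gives the exact sequence
\begin{equation}
\label{eqn:loc}
\bigoplus_{\text{points}}k^*\ra K_1(\cM^2)\ra C_1\ra C_0\ra K_0(\cM^2)\ra\bigoplus_{\text{curves}}\bZ.
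\end{equation}
It shows that $\ker(\rho)=\coker(C_2\ra K_1(\cM^2))$ surjects onto $H$ with divisible kernel. The first half of \eqref{eqn:claim} therefore follows from Lemma~\ref{lemm:roitman}.

The group $\coker(\rho)$ is the kernel of $K_0(\cM^2)\ra K_0(\cM^1)$. By \eqref{eqn:loc}, a torsion element of this kernel lies in the subgroup $\CH_0(Y)\subset K_0(\cM^2)$. Its image in $K_0(Y)$ is zero, so it vanishes by Lemma~\ref{lemm:roitman}. This proves the claim.

It follows from \eqref{eqn:claim} that $\rho\otimes\Lambda$ is injective. Let
$$
\partial:K_2(k(Y))\ra K_1(\cM^1)
$$
be the boundary map. Up to sign, $\rho\circ\partial$ is the sum of the tame symbols. Since $\gamma\in K_2(k(Y))\otimes\Lambda$ is unramified, its boundary vanishes in $K_1(\cM^1)\otimes\Lambda$, hence in $K_1(\cM^1;\Lambda)$. The exact sequence
$$
K_2(Y;\Lambda)\ra K_2(k(Y);\Lambda)\ra K_1(\cM^1;\Lambda)
$$
now provides $\kappa$.
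\end{proof}

The following proposition is all that will be used later. For Grothendieck groups and Chow groups, $\res$ and $\cores$ denote pullback and pushforward along an extension of the ground field.

\begin{prop}
\label{prop:pairing}
Let $Y$ be a smooth projective variety over $k$ of dimension at most three, and let $\gamma\in\Brnr(k(Y))$. There are homomorphisms
$$
\lambda_F:K_0(Y_F)\ra\Brnr(F),
$$
one for each finitely generated extension $F/k$, such that:
\begin{enumerate}
\item they commute with restriction and corestriction;
\item if $P\in Y(F)$ is given by an embedding $k(Y)\subset F$, then
$$\lambda_F[\cO_P]=\res_{F/k(Y)}\gamma.$$
\end{enumerate}
\end{prop}

\begin{proof}
Choose $\kappa$ as in Lemma~\ref{lemm:lift}. Let $p:Y_F\ra\Spec F$ be the structure map, and set
$$
\lambda_F(\xi)=b\bigl(p_*(\xi\cdot\kappa_F)\bigr)\in\Br(F).
$$
Flat base change and the projection formula give (1). The projection formula also gives $p_*([\cO_P]\cdot\kappa_F)=P^*\kappa$, which proves (2).

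It remains to see that the values are unramified. Let $A$ be the ring of a divisorial valuation of $F/k$. The scheme $Y_A$ is regular, so $\xi$ extends to $K_0(Y_A)$. As $Y_A$ is projective over $A$, the class $p_*(\xi\cdot\kappa_F)$ comes from $K_2(A;\Lambda)$. The same is true of its component in the summand $K_2(k;\Lambda)$ of \eqref{eqn:split}. Hence $\lambda_F(\xi)$ comes from $K_2(A;\Lambda)$, and its residue vanishes by localization.
\end{proof}

\section{Geometry of the special fiber}
\label{sect:fiber}

Set $z=1$ and
$$
g=x^2+y^2+1-2(xy+x+y)=(1+x-y)^2-4x.
$$
Then $U$ is the integral affine fourfold
\begin{equation}
\label{eqn:U}
U=\{s^2+xyt^2+xu^2+yg=0,\ \ xy\neq 0\}\subset\bA^5_k,
\end{equation}
and $\alpha=(x,y)$ is the class of an Azumaya algebra on $U$. Put $K=k(x,y)$ and $L=k(U)$. We have $L=K(Q)$, where $Q\subset\bP^3_K$ is the smooth quadric surface
$$
s^2+xyt^2+xu^2+ygv^2=0.
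$$
Its discriminant is the class of $g$, which is not a square in $K$.

Here are the precise forms of (O) and (T).

\begin{prop}
\label{prop:O}
The class $\alpha$ is nonzero in $\Br(L)$. For finitely generated extensions $F/k$, the rule $P\mapsto\cores_{F(P)/F}\alpha(P)$ on closed points defines homomorphisms
$$
\ev_F:\CH_0(U_F)\ra\Brnr(F),
$$
which commute with restriction and corestriction.
\end{prop}

\begin{prop}
\label{prop:T}
Let $F/L$ be a finite extension, and let $k\subset E\subset F$ be a subfield of transcendence degree at most three over $k$. Then
$$
\cores_{F/L}\res_{F/E}\gamma=0\qquad\text{for all }\gamma\in\Brnr(E).
$$
\end{prop}

We prove the first proposition in Section~\ref{subsect:boundary}, and the second in Sections~\ref{subsect:lines} and~\ref{subsect:transfers}.

\subsection{Vanishing at the boundary}
\label{subsect:boundary}
Following Schreieder \cite{Sch-bundles,Sch-slopes}, we replace the resolution of singularities by a vanishing statement. The use of Chow groups of an open subset is as in \cite{LS}.

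\begin{lemm}
\label{lemm:boundary}
Let $A\supset k$ be a complete discrete valuation ring with fraction field $F$. If $P\in U(F)$ does not lie in $U(A)$, then $\alpha(P)=0$.
\end{lemm}

\begin{proof}
Write $P=(x,y,s,t,u)$ and suppose that $\alpha(P)\neq 0$. Then the norm form $\langle 1,xy,x,y\rangle$ is anisotropic over $F$. In particular, none of $x$, $y$, $xy$ is a square.

Suppose first that $x$ and $y$ are units. Then $g\in A$, and one of $s,t,u$ has a pole. Dividing \eqref{eqn:U} by the square of a coordinate of least valuation, we obtain a point of the smooth conic $\langle 1,xy,x\rangle$ over the residue field. It lifts to $F$ by Hensel's lemma, a contradiction.

Otherwise, rescale and permute the triple $(x,y,1)$ to get $(x_1,x_2,x_3)\in A^3$ with $x_1$ a unit and $x_3$ in the maximal ideal. Up to a nonzero square factor, $g$ equals
$$
x_1^2+x_2^2+x_3^2-2(x_1x_2+x_1x_3+x_2x_3),
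$$
whose reduction is $(\bar x_1-\bar x_2)^2$. If $\bar x_1=\bar x_2$, then $x_1/x_2$ is a square, and so is one of $x$, $y$, $xy$. This was excluded. Hence $g=w^2$ for some $w\in F^*$. But then $(s,t,u,w)$ is a nontrivial zero of the norm form, again a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:O}]
The symbol $(x,y)$ is nonzero in $\Br(K)$. The Galois group of $K$ exchanges the two rulings of $Q$, so the invariant part of the geometric Picard group is generated by the hyperplane class. Thus $\Br(K)\ra\Br(K(Q))$ is injective, and $\alpha\neq 0$ in $\Br(L)$.

Let $P$ be a closed point of $U_F$. At a divisorial valuation of $F(P)/k$, either $P$ extends to the valuation ring, or $\alpha(P)$ vanishes over the completion by Lemma~\ref{lemm:boundary}. In both cases the residue is zero. So $\alpha(P)$ is unramified, and so is its corestriction.

Next let $\Gamma\subset U_F$ be a closed integral curve and $\varphi\in F(\Gamma)^*$. Let $\overline\Gamma$ be the regular projective model of $\Gamma$. The reciprocity law \cite[Section 2]{Rost}, applied to $\alpha\cup(\varphi)\in H^3(F(\Gamma),\bZ/2)$, reads
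$$
\sum_{c\in\overline\Gamma}\cores_{F(c)/F}\partial_c\bigl(\alpha\cup(\varphi)\bigr)=0.
$$
At a point $c$ of the normalization of $\Gamma$, the residue is $\mathrm{ord}_c(\varphi)\,\alpha(c)$. At the remaining points it is zero, by Lemma~\ref{lemm:boundary}. Thus $\ev_F(\mathrm{div}\,\varphi)=0$. The compatibilities with change of field follow from the usual formulas relating restriction and corestriction.
\end{proof}

\subsection{Lines on the generic fiber}
\label{subsect:lines}
Let $K'=K(\sqrt g)$, and let $C=Q\cap\{v=0\}$, a smooth conic. A line on $Q$ is determined by its ruling and by the point where it meets $C$. Hence the $K$-scheme of lines on $Q$ is $C_{K'}$. Let $M=K'(C)$ be its function field, and let $\ell\subset Q_M$ be the generic line.

\begin{lemm}
\label{lemm:rational}
The field $M$ is purely transcendental over $k$.
\end{lemm}

\begin{proof}
Let $a_1,a_2$ be the roots of the polynomial $T^2-(1+x-y)T+x$, whose discriminant is $g$. Then
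$$
K'=k(a_1,a_2),\qquad x=a_1a_2,\qquad y=(1-a_1)(1-a_2).
$$
In the coordinates $\sigma=s/(xu)$ and $\tau=t/u$, the conic $C_{K'}$ has the equation
$$
a_1a_2\,\sigma^2+(1-a_1)(1-a_2)\,\tau^2+1=0.
$$
This is linear in $a_1$, so $M=k(a_2,\sigma,\tau)$.
\end{proof}

Let $\delta\in Q(L)$ be the generic point. The tangent plane at $\delta$ cuts out a singular conic $S\subset Q_L$, which splits into two conjugate lines over the quadratic extension $L'=L(\sqrt g)$. Choose one of these lines. Since it contains the generic point of $Q$, it defines a dominant map $\Spec L'\ra C_{K'}$. In other words, it equals $\ell_{L'}$ for an embedding $M\subset L'$ over $K$.

The projection $\nu:\ell_{L'}\ra S$ is the normalization of $S$. The quotient $\nu_*\cO_{\ell_{L'}}/\cO_S$ is supported at $\delta$ and has length one, as one sees over $\overline L$. Since $S$ is a plane section, we obtain in $K_0(Q_L)$ the relation
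\begin{equation}
\label{eqn:point}
[\cO_\delta]=\cores_{L'/L}\res_{L'/M}[\cO_\ell]-\res_{L/K}\bigl([\cO_Q]-[\cO_Q(-1)]\bigr).
\end{equation}

\subsection{Transfers from threefolds}
\label{subsect:transfers}

\begin{proof}[Proof of Proposition~\ref{prop:T}]
Resolution of singularities holds in dimension at most three in every characteristic \cite{CP}, so $E$ has a smooth projective model $Y$ over $k$. Let $\lambda$ be the system of homomorphisms attached to $\gamma$ by Proposition~\ref{prop:pairing}. The inclusion $E\subset F$ gives a point $P\in Y(F)$. Put
$$
\xi=\cores_{F/L}[\cO_P]\in K_0(Y_L),
$$
so that $\lambda_L(\xi)=\cores_{F/L}\res_{F/E}\gamma$.

The scheme $Y\times_k Q$ is regular, and $Y_L$ is its generic fiber over $Q$. Hence $\xi$ extends to a class $\Xi\in K_0(Y\times_kQ)$. For a finitely generated extension $K_1/K$, let $p_1,p_2$ be the two projections of $Y_{K_1}\times_{K_1}Q_{K_1}$, and define
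$$
\mu_{K_1}:K_0(Q_{K_1})\ra\Brnr(K_1),\qquad
\mu_{K_1}(\zeta)=\lambda_{K_1}\bigl(p_{1*}(\Xi_{K_1}\cdot p_2^*\zeta)\bigr).
$$
The values are unramified over $k$, and not only over $K$, because this is true of $\lambda$. By base change and the projection formula, the maps $\mu$ commute with restriction and corestriction, and
$$
\mu_L[\cO_\delta]=\lambda_L(\xi).
$$
The fields $K$ and $M$ are purely transcendental over $k$, the latter by Lemma~\ref{lemm:rational}. Therefore $\mu_K=0$ and $\mu_M=0$. Applying $\mu_L$ to \eqref{eqn:point} gives $\lambda_L(\xi)=0$.
\end{proof}

\section{Proof of Theorems~\ref{theo:main} and~\ref{theo:Q}}
\label{sect:proof}

Let $X$ be an integral proper variety over an infinite field $k_1$. Put $F=k_1(X)$, and let $\delta_X\in\CH_0(X_F)$ be the class of the generic point. We say that an element of $\CH_0(X_F)$ \emph{comes from dimension three} if it is a finite sum of classes
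\begin{equation}
\label{eqn:term}
\cores_{F'/F}\res_{F'/E}\theta,\qquad\theta\in\CH_0(X_E),
\end{equation}
where $F'/F$ is finite and $k_1\subset E\subset F'$ has transcendence degree at most three over $k_1$. A decomposition of the diagonal is such an expression for $\delta_X$ with $E=k_1$ and $F'=F$.

\begin{lemm}
\label{lemm:odd}
Let $Y$ be a $k_1$-variety of dimension at most three, $W\subset Y\times\bP^N$ an open subset, and $\phi:W\ra X$ a morphism. Suppose that a subvariety $Z\subset W$ is dominant and generically finite of degree $m$ over $X$. Then $m\delta_X$ comes from dimension three.
\end{lemm}

\begin{proof}
Put $F'=k_1(Z)$, and let $w\in W(F')$ be the generic point of $Z$. Then $m\delta_X=\cores_{F'/F}[\phi(w)]$. Let $y$ be the image of $w$ in $Y$, and put $E=k_1(y)\subset F'$. The fiber $W_y$ is a nonempty open subset of $\bP^N_E$, so it has an $E$-point $w_0$. Join $w$ to $w_0$ by a line in $\bP^N_{F'}$. Since $X$ is proper, $\phi$ extends to this line. Hence $[\phi(w)]=\res_{F'/E}[\phi(w_0)]$ in $\CH_0(X_{F'})$.
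\end{proof}

\begin{theo}
\label{theo:special}
Let $R$ be a complete discrete valuation ring with fraction field $k_1$ and algebraically closed residue field $k$ of characteristic different from two. Let $\cX\ra\Spec R$ be flat and proper, with geometrically integral generic fiber $X$. Assume that the special fiber has an open subscheme isomorphic to $U$. Then no odd multiple of $\delta_X$ comes from dimension three, and $X_{\bar k_1}$ satisfies the conclusions of Theorem~\ref{theo:main}.
\end{theo}

\begin{proof}
Let $B$ be a discrete valuation ring dominating $R$, with fraction field $F_B$ and residue field $k_B$. Specialization on $\cX_B$ \cite[Section 20.3]{Fulton}, followed by restriction to $U$, gives a homomorphism
$$
\spe_B:\CH_0(X_{F_B})\ra\CH_0(U_{k_B}).
$$
Specialization takes the generic fiber of a subscheme finite and flat over $B$ to its special fiber. It therefore commutes with extensions of $B$, whether or not they are ramified.

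Let $A$ be the local ring of $\cX$ at the generic point of $U$. Since $U$ is reduced, a uniformizer of $R$ generates the maximal ideal of $A$. So $A$ is a discrete valuation ring with fraction field $F$ and residue field $L$. It is excellent, being essentially of finite type over $R$. The class $\spe_A(\delta_X)$ is that of the generic point of $U$, and hence
\begin{equation}
\label{eqn:nonzero}
\ev_L(\spe_A\delta_X)=\alpha.
\end{equation}

Now consider a class of the form \eqref{eqn:term}. The integral closure of $A$ in $F'$ is finite over $A$. Let $B_j$ be its localizations at maximal ideals, with ramification indices $e_j$ and residue fields $L_j$, which are finite over $L$. Each $A_j=B_j\cap E$ is a discrete valuation ring dominating $R$. Its residue field $E_j\subset L_j$ has transcendence degree at most three over $k$, since elements of $A_j$ with algebraically independent reductions are algebraically independent over $k_1$. Intersection with the divisor of a uniformizer of $A$ commutes with finite pushforward, so
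$$
\spe_A(\cores_{F'/F}\res_{F'/E}\theta)=\sum_je_j\cores_{L_j/L}\res_{L_j/E_j}(\spe_{A_j}\theta).
$$
By Proposition~\ref{prop:O}, the map $\ev_L$ sends this to
$$
\sum_je_j\cores_{L_j/L}\res_{L_j/E_j}\gamma_j,\qquad
\gamma_j=\ev_{E_j}(\spe_{A_j}\theta)\in\Brnr(E_j).
$$
Every term vanishes by Proposition~\ref{prop:T}. Thus $\ev_L\circ\spe_A$ kills all classes that come from dimension three. Since $\alpha$ has order two in $\Br(L)$, equation \eqref{eqn:nonzero} proves the first assertion.

Suppose that $Y,W,\phi,Z$ as in Theorem~\ref{theo:main} exist over $\bar k_1$, with $Z$ of odd degree. They are defined over a finite extension of $k_1$, and our hypotheses persist when $R$ is replaced by its integral closure in that extension. Lemma~\ref{lemm:odd} then contradicts the first assertion.

Finally, suppose that $X\times\bP^r$ is birational to $Y\times\bP^N$ over $\bar k_1$. Take for $W$ a common dense open subset, for $\phi$ the projection to $X$, and for $Z$ the intersection of $W$ with a general slice $X\times\{\mathrm{pt}\}$. Then $Z$ has degree one, so $\dim Y\ge 4$.
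\end{proof}

The existence of $Y,W,\phi,Z$ with $Z$ of odd degree is unaffected by an extension of algebraically closed ground fields. Indeed, such data over the larger field spread out over a variety over the smaller one, and can then be restricted to a general closed point. We may therefore choose the ground field conveniently.

\begin{proof}[Proof of Theorem~\ref{theo:main}]
Outside a countable union of hypersurfaces, the coefficients of $f$ are algebraically independent over the prime field. By the preceding remark, it suffices to treat one such form, over any algebraically closed field of the given characteristic.

Choose $k$ and a quartic form $f_1$ over $k$ with algebraically independent coefficients. Put $R=k[[\pi]]$ and $f=f_0+\pi f_1$. The coefficients of $f$ are again algebraically independent. The equation $s^2+f=0$ defines a finite flat double cover of $\bP^4_R$ with special fiber $V\supset U$. Now apply Theorem~\ref{theo:special}.
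\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:Q}]
Let $p$ be the given prime, and apply Theorem~\ref{theo:special} to $s^2+f=0$ over the Witt vectors of $\overline{\mathbb F}_p$. The generic fiber is geometrically integral because $V$ is. The conclusions descend to $\overline\bQ$ and hence hold over $\bC$. In the example, the quartic reduces to $f_0$ modulo $3$. It reduces to a nonzero multiple of the Fermat quartic modulo $5$, so $X_f$ is smooth.
\end{proof}

\begin{rema}
The proof uses only that some member of the family contains $U$ as an open subscheme. Hence Theorem~\ref{theo:main} also holds for very general
\begin{itemize}
\item double covers of $\bP^4$ branched in degree $2d\ge 4$, by specializing to $s^2+z^{2d-4}f_0=0$;
\item hypersurfaces of degree $d\ge 4$ in $\bP^5$, by homogenizing \eqref{eqn:U} to degree $d$;
\item hypersurfaces of bidegree $(2,2)$ in $\bP^2\times\bP^3$, since the substitution $s=ys_1$, $u=yu_1$ turns \eqref{eqn:U} into $ys_1^2+xt^2+xyu_1^2+g=0$.
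\end{itemize}
Over $\bC$, the last family has smooth rational members \cite{HPT}. Thus the least dimension of a stably birational model takes both values $0$ and $4$ in a connected smooth projective family of fourfolds.
\end{rema}

\end{document}
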